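# Cutoff for bounded-degree Cayley graphs of SL₂(𝔽ₚ) and of finite simple groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely supported Zariski-dense random walk on $SL_2(\mathbb Z)$, reduced modulo $p$, has cutoff at the entropic time for almost all primes $p$. We also prove that, for any fixed $k\ge2$, the Cayley graph of a finite simple group of Lie type of bounded rank on $k$ random generators has the cutoff time, limit profile and typical distance of a Ramanujan graph. The main tool is a sharp bound on the probability that a random walk lies in a subvariety of exponentially large degree.

## 1. Introduction

Peres conjectured in 2004 that lazy random walks on bounded-degree vertex-transitive expanders have cutoff (see [LP, Al]). Two basic families of such expanders are:

* Cayley graphs of $SL_2(\mathbb F_p)$ for a fixed set of integer matrices;
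* Cayley graphs of finite simple groups of Lie type of bounded rank, for a fixed number of random generators.

We prove cutoff for the first family at almost all primes, and for the second with high probability.

### Previous results

Bourgain and Gamburd [BG] and Breuillard, Green, Guralnick and Tao [BGGT] proved that these graphs are expanders. Becker and Breuillard [BB2] made this uniform in the generators for most primes. Expansion determines the mixing time and the typical distance only up to a constant factor.

Lubetzky and Peres [LP] proved cutoff and optimal typical distance for Ramanujan graphs; the distance result is also due to Sardari [Sa]. The Ramanujan hypothesis has since been weakened to an asymptotically optimal spectral radius [BL], to Sarnak–Xue density [GK2], and to long-range expansion [Al]. None of these hypotheses is known for the two families above. Rivin and Sardari [RS] and Golubev and Kamber [GK2] obtained optimal results for certain Schreier graphs on the projective line. For random Cayley graphs, [RS] gives numerical evidence.

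Zhu [Zh] recently proved cutoff for random Cayley graphs of arbitrary groups of order $n$ with $2^{14}\log n\le k\le n^{o(1)}$ generators. To my knowledge, cutoff with a fixed number of random generators was open even for $PSL_2(\mathbb F_p)$. So was cutoff for the first family along any infinite set of primes.

### New results

Let $\mu$ be a finitely supported probability measure whose support generates a group $\Gamma$. Let $X_t$ have law $\mu_t=\mu^{*t}$, and let $h=\lim H(\mu_t)/t$ be the asymptotic entropy. For a homomorphism $\pi$ from $\Gamma$ to a group $Q$ of order $n$, put
$$\operatorname{tv}(t)=\|\pi_*\mu_t-\mathrm{unif}_Q\|_{TV},\qquad F_n(t)=\mathbb P\big(\mu_t(X_t)>1/n\big).$$
The function $F_n$ depends only on the walk on $\Gamma$, and it measures the counting obstruction to mixing. We show that there is no other obstruction, in the following sense. For a constant $C$ independent of $n$, and $s=\lceil C\log\log n\rceil$,
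$$F_n(t+s)-\frac1{\log n}\le \operatorname{tv}(t)\le F_n(t-s)+\frac1{\log n}\qquad(t\ge s).\tag{1}$$

**Theorem A (random generators).** Fix $k\ge2$. Let $Q$ be a finite simple group of Lie type of bounded rank and order $n\to\infty$. Choose $a_1,\dots,a_k\in Q$ independently and uniformly, and consider simple random walk with steps $a_i^{\pm1}$. With probability $1-O(\log^{-2}n)$, (1) holds with $\Gamma$ the free group of rank $k$. On these events:

1. For each fixed $z\in\mathbb R$, with $\Phi$ the standard normal distribution function,
$$\operatorname{tv}\left(\left\lfloor\frac{k}{k-1}\log_{2k-1}n+z\sqrt{\frac{k(2k-1)}{(k-1)^3}\log_{2k-1}n}\right\rfloor\right)\longrightarrow\Phi(-z).$$
2. All but $o(n)$ vertices of the Cayley graph are at distance $\log_{2k-1}n+O(\log\log n)$ from the identity.

**Theorem B (fixed generators).** Let $\Gamma\le SL_2(\mathbb Z)$ be finitely generated and Zariski dense, and let $\pi:\Gamma\to SL_2(\mathbb F_p)$ be reduction modulo $p$.

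1. For every finitely supported $\mu$ generating $\Gamma$, symmetric or not, (1) holds along a set of primes of density one. Along this set the walk has cutoff at time $3\log p/h$.
2. For simple random walk on a free basis of $\Gamma$, both conclusions of Theorem A hold along a set of primes of density one.
3. Let $S$ be any finite generating set of $\Gamma$, whose word balls of radius $R$ have size $e^{(v+o(1))R}$. Along a set of primes of density one, all but $o(p^3)$ elements of $SL_2(\mathbb F_p)$ have word length $(3/v+o(1))\log p$.

For example, part 1 applies to the elementary matrices. For Lubotzky's generators $\left(\begin{smallmatrix}1&\pm3\\0&1\end{smallmatrix}\right),\left(\begin{smallmatrix}1&0\\\pm3&1\end{smallmatrix}\right)$, the cutoff time is $6\log_3p$. We do not obtain Theorem B for every prime, or for fixed generators in higher rank.

Both theorems rest on the following estimate. The degree of an algebraic set means the sum of the degrees of its irreducible components.

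**Theorem C.** Let $K$ be algebraically closed. Let $\mathbf G\le SL_\ell(K)$ be a connected algebraic group of dimension $d$, cut out in matrix space by equations of degree at most $D_0$. Suppose that $\Gamma\le\mathbf G$ is nonamenable and virtually free, and that all its nonamenable subgroups are Zariski dense in $\mathbf G$. Then for all $t\ge0$, all $N>0$, and every closed $V\subseteq\mathbf G$ of pure dimension $m$,
$$\mu_t\{x\in V:\mu_t(x)\le N^{-d}\}\le C\left(\frac{\deg V}{N^{d-m}}\right)^{1/3}.$$
The constant $C$ depends only on $\ell$, $D_0$ and the abstract pair $(\Gamma,\mu)$.

Thus $X_t$ avoids any given hypersurface of degree $e^{(h/d-\varepsilon)t}$ with high probability. The exponent $h/d$ is optimal, because any $M$ points lie on a hypersurface of degree $O(M^{1/d})$. For exponential escape from subvarieties without a sharp exponent, see [BB1].

### Method

We start from the idea of Golubev and Kamber [GK1], following [LP], that cutoff comes from temperedness. One splits the walk into nearly uniform pieces. In a tempered representation, a piece spread over $M$ elements has norm about $M^{-1/2}$.

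We do not know such a bound on our finite quotients. However, the action of $\Gamma$ on the set of *proper subvarieties of $\mathbf G$* is tempered, and applying the idea there gives Theorem C.

To pass to finite groups, we average over the prime or the generators. Averaging is also used in [EV, BV] for one-dimensional walks. Applied to a single pair of words, averaging over primes bounds the collision probability only by about $1/p$, whereas $SL_2$ requires $1/p^3$. We apply it instead to one large determinant. This step is inspired by the determinant method [HB] and by Walsh's work on ill-distributed sets [Wa].

## 2. Standard results used

Let $\Gamma$ be finitely generated, virtually free and nonamenable, with regular representation $\lambda$.

**(F1)** (Kesten; Derriennic–Guivarc'h [DG].) There is $\rho<1$ with $\|\lambda(\mu_t)\|\ll\rho^t$. In particular, $\max\mu_t\ll\rho^t$.

**(F2)** (Shannon's theorem for random walks [KV].) We have $-t^{-1}\log\mu_t(X_t)\to h$ in probability. By (F1), $h>0$.

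**(F3)** (Rapid decay [Ha, Jo].) If $f$ is supported in the ball of radius $r$, then $\|\lambda(f)\|\le C(1+r)^C\|f\|_2$. Permutation representations with amenable stabilizers are tempered, that is, weakly contained in $\lambda$. So $f$ acts on them with norm at most $\|\lambda(f)\|$.

**(F4)** [BG] If a finite set generates a nonamenable subgroup of $SL_2(\mathbb Z)$, its Cayley graphs on $SL_2(\mathbb F_p)$ are connected and have a uniform spectral gap for large $p$.

**(F5)** [BGGT, Theorem 1.2] For $Q$ as in Theorem A, with probability $1-O(n^{-\delta})$, averaging over $a_1^{\pm1},a_2^{\pm1}$ has norm at most $1-\delta$ on mean-zero functions. Here $\delta>0$ depends only on the rank.

**(F6)** [BGGT, §2 and Appendix D] A semisimple group over an uncountable algebraically closed field contains a free subgroup of rank $k$ in which every noncommuting pair generates a Zariski-dense subgroup.

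## 3. Enclosing a variety by equations of low degree

The next lemma is essentially contained in the Hilbert function estimates of Chardin and Philippon [Ch, CP]. We include a proof valid in every characteristic.

**Lemma 1.** Let $V\subseteq K^b$ have pure dimension $m$, and let $D\ge1$ be an integer. Let $W$ be the common zero set of the polynomials of degree at most $D$ that vanish on $V$. If $W_i$ is the union of the $i$-dimensional components of $W$, then
$$\deg W_i\le(2b)^bD^{m-i}\deg V.$$

*Proof.* Let $H_Z(D)$ be the dimension of the space of restrictions to $Z$ of polynomials of degree at most $D$. By definition, $H_W(D)=H_V(D)$. We first prove three facts.

(a) *$H_V(D)\le(D+1)^m\deg V$.*

We may assume that $V$ is irreducible and $m\ge1$. Take $D+1$ general hyperplane sections of $V$. Each has degree $\deg V$, and no two share a component. By Bézout's inequality, a polynomial of degree at most $D$ vanishing on all of them vanishes on $V$. Now induct on $m$.

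(b) *$H_W(bD)\le b^bH_W(D)$.*

For a monomial order refining degree, $H_W(D)$ counts the standard monomials of degree at most $D$ for the ideal of $W$. Divisors of standard monomials are standard. The map $\alpha\mapsto\lfloor\alpha/b\rfloor$ on exponent vectors has fibres of size at most $b^b$, which proves (b).

(c) *If $Z$ consists of isolated common zeros of a family of polynomials of degree at most $D$, then $H_Z(bD)=|Z|$.*

The points of $Z$ remain isolated zeros of $b$ general linear combinations $f_1,\dots,f_b$ of the family. Consider the finite-dimensional algebra
$$\mathcal A=\prod_{z\in Z}\mathcal O_{K^b,z}/(f_1,\dots,f_b),$$
which is a quotient of $K[x]$. Write $f_i(x)-f_i(y)=\sum_j u_{ij}(x,y)(x_j-y_j)$ with $\deg u_{ij}<D$, and set $J=\det(u_{ij})$. By Cramer's rule, $(x_j-y_j)J=0$ in $\mathcal A\otimes\mathcal A$. Hence the map
$$\mathcal A^*\to\mathcal A,\qquad \xi\mapsto(\mathrm{id}\otimes\xi)J$$
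is $\mathcal A$-linear.

A nonzero kernel would contain a simple submodule, and hence evaluation at some $z\in Z$. But $J(x,z)$ is nonzero in $\mathcal O_{K^b,z}/(f)$, since it generates the socle by Wiebe's lemma [BH, §2.3]. The map is therefore bijective. So $\mathcal A$ is spanned by polynomials of degree at most $bD$, and (c) follows.

To finish, intersect $W$ with $i$ hypersurfaces, each a union of $D$ general hyperplanes. The intersection is defined in degree at most $D$, and it has $D^i\deg W_i$ distinct isolated points on $W_i$. By (c), (b) and (a),
$$D^i\deg W_i\le H_W(bD)\le b^bH_V(D)\le(2b)^bD^m\deg V.\qquad\square$$

## 4. Proof of Theorem C

Put $b=\ell^2$ and $c_0=(2b)^b$. Left translations are linear on matrix space, so they preserve degrees of polynomials and of varieties.

Let $\mu_{t,N}$ be the restriction of $\mu_t$ to $\{x:\mu_t(x)\le N^{-d}\}$. This measure decreases as $N$ increases. For suitable constants $A,\Lambda$ we prove that
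$$\mu_{t,N}(V)\le\Psi_m(\deg V,N),\qquad\Psi_m(L,N):=\big(A\Lambda^{-m^2}LN^{m-d}\big)^{1/3}.\tag{2}$$
The factor $\Lambda^{-m^2}$ will absorb the error terms coming from other dimensions.

### Choice of constants

For an integer $r\ge1$, let $\Sigma=\operatorname{supp}\mu_r$ and
$$\Sigma_j=\{g:2^{-j-1}<\mu_r(g)\le2^{-j}\},\qquad f_j=\mu_r1_{\Sigma_j}.$$
Throughout, $j\ge0$ ranges over the indices with $\Sigma_j\ne\emptyset$. Since $\|f_j\|_2^2\le2^{-j}$, (F3) gives a polynomial $P$ such that
$$\|\lambda(f_j)\|^2\le P(r)2^{-j}.\tag{3}$$
By (F1), $2^{-j}\ll\rho^r$ for all these $j$. We can therefore fix $r$ so that
$$3\big(2c_0P(r)\big)^{1/3}\sum_j2^{-j/(3d)}\le\tfrac12.\tag{4}$$
Let $\beta=\min_j2^{-(j+1)/d}$, and fix $\Lambda\ge1$ with
$$d\big(2c_0|\Sigma|^2\beta^{-d}/\Lambda\big)^{1/3}\le\tfrac12.\tag{5}$$
Fix $N_0\ge D_0\Lambda^{2d}$ so large that $\mu_{t,N_0}=0$ for all $t<r$. Finally, put $A=\Lambda^{d^2}N_0^d$.

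### The induction

If $V$ is nonempty and either $m=d$ or $N\le N_0$, the right side of (2) is at least $1$. If $m=0$, (2) follows from $\mu_{t,N}(V)\le\min(1,|V|N^{-d})$. If $t<r$ and $N>N_0$, the left side vanishes.

We now induct on $t$, simultaneously for all $N$, $m$ and $V$. Assume that $t\ge r$, $N>N_0$ and $1\le m<d$. Write $L=\deg V$ and $\Psi=\Psi_m(L,N)$.

Let $N_j=2^{-(j+1)/d}N\ge\beta N$. Since $\mu_t(gx)\ge\mu_r(g)\mu_{t-r}(x)$, the conditions $g\in\Sigma_j$ and $\mu_t(gx)\le N^{-d}$ imply $\mu_{t-r}(x)\le N_j^{-d}$. Therefore
$$\mu_{t,N}(V)\le\sum_j\int\Theta_j\,d\mu_{t-r,N_j},\qquad\Theta_j(x)=\sum_gf_j(g)1_V(gx).\tag{6}$$
Note that $\sum_j\Theta_j\le1$.

Apply Lemma 1 to $V$ with $D=\lceil N\Lambda^{-2m}\rceil$. Since $D\ge D_0$, we have $V\subseteq W\subseteq\mathbf G$.

### The exceptional set

For $i>m$, put $E_i=\bigcup_{g\in\Sigma}g^{-1}W_i$.

Next consider all $g,g'\in\Sigma$ and all components $Y$ of $g'^{-1}V$ with $Y\not\subseteq g^{-1}W$. For each such triple, choose a polynomial of degree at most $D$ that vanishes on $g^{-1}W$ but not on $Y$. Its zero set in $Y$ is empty or of pure dimension $m-1$, and has degree at most $D\deg Y$. Let $E_{m-1}$ be the union of these zero sets.

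For each $i\in\{m-1,m+1,\dots,d\}$, we have
$$\deg E_i\le c_0|\Sigma|^2LD^{m-i}\le2c_0|\Sigma|^2L\,(N\Lambda^{-2m})^{m-i}.$$
Since $m^2-i^2-2m(m-i)=-(m-i)^2$, the induction hypothesis gives
$$\mu_{t-r,\beta N}(E_i)\le\big(2c_0|\Sigma|^2\beta^{-d}\Lambda^{-(m-i)^2}\big)^{1/3}\,\Psi.$$
By (5), the set $E=\bigcup_iE_i$ contributes at most $\Psi/2$ to (6).

### The main term

Let $\mathcal Y$ be the set of irreducible $m$-dimensional subvarieties of $\mathbf G$, and give $Y\in\mathcal Y$ the $\Gamma$-invariant weight $\deg Y$. For $y\in Y$, the stabilizer of $Y$ in $\Gamma$ lies in $Yy^{-1}$. It is thus not Zariski dense, and so it is amenable. Hence the weighted space $\ell^2(\mathcal Y)$ is tempered.

Let $\mathcal W\subset\mathcal Y$ be the set of components of $W_m$, and put
$$\theta_j(Y)=\sum_gf_j(g)1_{\mathcal W}(gY).$$
By (F3), (3) and Lemma 1,
$$\sum_Y\theta_j(Y)^2\deg Y\le P(r)2^{-j}\deg W_m\le c_0P(r)2^{-j}L.$$
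For $u>0$, the finite union $V_{j,u}=\bigcup\{Y:\theta_j(Y)>u\}$ therefore satisfies
$$\deg V_{j,u}\le c_0P(r)2^{-j}u^{-2}L.\tag{7}$$

We claim that if $x\notin E$ and $\Theta_j(x)>u$, then $x\in V_{j,u}$. Choose $g'\in\Sigma$ and a component $Y$ of $g'^{-1}V$ through $x$. Suppose that $g\in\Sigma$ and $gx\in V$. Then $x\in Y\cap g^{-1}W$. Since $x\notin E_{m-1}$, it follows that $gY\subseteq W$. Since $x\notin E_i$ for $i>m$, the variety $gY$ lies in no component of $W$ of dimension greater than $m$. Thus $gY\in\mathcal W$. This shows that $\theta_j(Y)\ge\Theta_j(x)$, and proves the claim.

By the claim, the induction hypothesis and (7), the complement of $E$ contributes to (6) at most
$$\begin{aligned}\sum_j\int_0^1\mu_{t-r,N_j}(V_{j,u})\,du
&\le\Psi\sum_j\big(c_0P(r)2^{-j}2^{(j+1)(d-m)/d}\big)^{1/3}\int_0^1u^{-2/3}du\\
&\le3\Psi\big(2c_0P(r)\big)^{1/3}\sum_j2^{-jm/(3d)}.\end{aligned}$$
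As $m\ge1$, this is at most $\Psi/2$ by (4). This proves (2), and hence Theorem C. $\square$

## 5. Passing to finite groups

We treat two models of a random homomorphism $\pi:\Gamma\to Q$ together. Each has a large parameter $q$ with $n=|Q|\asymp q^d$. In each, $\pi$ factors through a map $\tilde\pi$ to a central extension $\tilde Q$ of $Q$ with bounded kernel. Implied constants may depend on $\mu$, $k$ and the rank.

**Model A.** Here $\Gamma$ is free of rank $k$, and $\mu$ is simple random walk. For large $n$, write $Q=\tilde Q/Z(\tilde Q)$ with $\tilde Q=\mathbf G^\sigma$. Here $\mathbf G$ is simple and simply connected over $\overline{\mathbb F}_p$, and $\sigma$ is a Steinberg endomorphism. The map $\tilde\pi$ is given by a uniform tuple $a\in\tilde Q^k$.

For each of the finitely many root systems, fix an embedding of the Chevalley group in some $SL_\ell$ over $\mathbb Z$. Then $\ell$ and $D_0$ are bounded. We may take $\sigma=\tau\circ\mathrm{Fr}_q$, where $\mathrm{Fr}_q$ raises matrix entries to the $q$-th power and $q$ is a power of $p$. The map $\tau$ is the identity, a graph automorphism, or an exceptional isogeny with $p\le3$ and $\tau^2=\mathrm{Fr}_p$. In all cases $n\asymp q^d$.

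Let $K$ be the algebraic closure of the function field of $\mathbf G^k$, and map $\Gamma$ to $\mathbf G(K)$ by the generic tuple. This map is injective, and every noncommuting pair generates a Zariski-dense subgroup. To see this, note that a subgroup is dense exactly when, for every $D$, the evaluations on it of the monomials of degree at most $D$ have rank $H_{\mathbf G}(D)$. Both properties are therefore witnessed by the nonvanishing of polynomials over $\overline{\mathbb F}_p$ in the tuple. They hold for some tuple by (F6), so they hold for the generic one. Thus Theorem C applies, with a constant independent of $p$ and $q$.

**Model B.** Here $\Gamma$ and $\mu$ are as in Theorem B, $\mathbf G=SL_2$ and $K=\mathbb C$. The map $\pi=\tilde\pi$ is reduction modulo a uniformly chosen prime $p\in[q,2q)$. Theorem C applies because $SL_2(\mathbb Z)$ is virtually free and proper algebraic subgroups of $SL_2$ are virtually solvable.

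Model A needs a Schwartz–Zippel lemma with multiplicities. For affine space this is due to Dvir, Kopparty, Saraf and Sudan [DKSS]. The following proof covers the twisted groups as well.

**Lemma 2.** In Model A, let $\Delta$ be a polynomial over $\overline{\mathbb F}_p$ in the matrix entries that is not identically zero on $\mathbf H=\mathbf G^k$. Let $\operatorname{ord}_a\Delta$ be its order of vanishing on $\mathbf H$ at $a$. Then
$$\frac1{|\mathbf H^\sigma|}\sum_{a\in\mathbf H^\sigma}\operatorname{ord}_a\Delta\ll\frac{\deg\Delta}{q}.$$

*Proof.* By the Lang–Steinberg theorem, $\mathcal L(x)=x^{-1}\sigma(x)$ is a surjective étale map identifying $\mathbf H^\sigma\backslash\mathbf H$ with $\mathbf H$. Hence
$$\prod_{a\in\mathbf H^\sigma}\Delta(ax)=\Pi(\mathcal L(x))$$
for a nonzero regular function $\Pi$, and $\operatorname{ord}_1\Pi=\sum_a\operatorname{ord}_a\Delta$.

In the coordinates of the big Bruhat cell, take a line through $1$ on which $\Pi$ is not identically zero. This gives $\gamma\in\mathbf H(\overline{\mathbb F}_p(u))$ with $\gamma(0)=1$, whose entries are rational functions of bounded degree. The nonzero rational function $\varphi=\Pi(\gamma)$ vanishes at $0$ to order at least $\operatorname{ord}_1\Pi$. It therefore suffices to bound its number of poles.

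Choose $x$ over the algebraic closure of $\overline{\mathbb F}_p(u)$ with $\mathcal L(x)=\gamma$. For each $w\in\mathbb P^1(\overline{\mathbb F}_p)$, extend $|f|_w=e^{-\operatorname{ord}_wf}$ to this closure. For a tuple $y$ of matrices, let $\eta_w(y)$ be the maximum of $\log^+|\cdot|_w$ over its entries.

Either $\mathrm{Fr}_q(x)=\tau^{-1}(\sigma(x))$ or $\mathrm{Fr}_{pq}(x)=\tau(\sigma(x))$ is given by polynomials of bounded degree in $\sigma(x)=x\gamma$. Hence
$$q\,\eta_w(x)\ll\eta_w(x)+\eta_w(\gamma),$$
and so $\eta_w(x)\ll\eta_w(\gamma)/q$ for large $q$. Since $\varphi=\prod_a\Delta(ax)$, its number of poles is
$$\sum_w\log^+|\varphi|_w\le|\mathbf H^\sigma|\deg\Delta\sum_w\eta_w(x)\ll\frac{|\mathbf H^\sigma|\deg\Delta}{q}\sum_w\eta_w(\gamma).$$
The last sum is bounded. $\square$

**Proposition 3.** Fix $C_0$, and let $\log q\le T\le q^{1/4}$. In either model, the following holds with probability $1-O(1/T)$. For all $t\le C_0\log q$ and all $B\subseteq Q$ with $|B|\le nT^{-4d-1}$,
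$$\mu_t\{x:\pi(x)\in B,\ \mu_t(x)\le1/n\}\ll1/T.$$

*Proof.* Put $D=\lfloor q/T^4\rfloor$ and $M=\binom{D+d}{d}\gg nT^{-4d}$. Some $d$ matrix entries are algebraically independent on $\mathbf G$, so $H_{\mathbf G}(D)\ge M$.

Fix $t$, and sample $x_1,\dots,x_M$ from $\mu_t$, independently of each other and of $\pi$. Form the matrix over $K$ whose $i$-th row lists the values at $x_i$ of all monomials of degree at most $D$. Let $I$ be the set of indices of rows that are not in the span of the preceding rows.

Given $x_1,\dots,x_{i-1}$, some polynomial of degree at most $D$ vanishes at these points but not on $\mathbf G$. If $i\notin I$, it also vanishes at $x_i$. Its zero set in $\mathbf G$ is empty or a hypersurface of degree $O(D)$. Theorem C with $N=n^{1/d}$ gives
$$\mathbb P\big(i\notin I,\ \mu_t(x_i)\le1/n\big)\ll(D/q)^{1/3}\le1/T.\tag{8}$$

Choose a nonzero $|I|\times|I|$ minor $\Delta$ of the rows in $I$, depending only on the sample. Let
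$$c_t=|I|-|\{\tilde\pi(x_i):i\in I\}|$$
be the number of collisions among these rows. By subtracting rows with equal images under $\tilde\pi$, we can make $c_t$ rows vanish on specialization without changing $\Delta$.

* In Model A, $\Delta$ is a polynomial in the tuple of degree $O(MD\log q)$, and $\operatorname{ord}_a\Delta\ge c_t$. We apply Lemma 2.
* In Model B, $\Delta$ is a nonzero integer with $\log|\Delta|\ll MD\log q$, and $p^{c_t}\mid\Delta$. Hence $\sum_pc_t\ll MD$, and there are $\gg q/\log q$ primes in $[q,2q)$.

In both models, for every sample,
$$\mathbb E_\pi\,c_t\ll MD\log q/q\le MT^{-3}.$$
Average over the sample, sum over $t\le C_0\log q$, and apply Markov's inequality. With probability $1-O(1/T)$, the map $\pi$ satisfies $\mathbb E[c_t\mid\pi]\le M/T$ for all these $t$.

Fix such a $\pi$ and any admissible $B$. At most $O(|B|)+c_t$ indices $i\in I$ have $\pi(x_i)\in B$. Taking expectations over the sample and using (8), we get
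$$M\,\mu_t\{x:\pi(x)\in B,\ \mu_t(x)\le1/n\}\ll|B|+M/T\ll M/T.\qquad\square$$

## 6. Proofs of Theorems A and B

### Spectral gap

There are $\kappa<1$ and $0<\delta\le1/4$ such that, with probability $1-O(q^{-\delta})$,
$$\|\pi_*\mu_s*f\|_2\ll\kappa^s\|f\|_2\qquad\text{for all }s\ge0\text{ and all mean-zero }f.\tag{9}$$
In Model A this follows from (F5).

In Model B, use (F1) to choose $j$ with $\|\lambda(\mu_j)\|<1$, and write $\check\mu_j(g)=\mu_j(g^{-1})$. By Kesten's criterion, the support of $\check\mu_j*\mu_j$ generates a nonamenable group. This measure acts as a positive semidefinite operator. By (F4), its norm on mean-zero functions on $SL_2(\mathbb F_p)$ is therefore bounded away from $1$. This gives (9).

### Proof of (1)

Let $\log q\le T\le q^\delta$, and let $s=\lceil C\log T\rceil$ with $C$ large. Take $C_0$ large, and assume (9) and the conclusion of Proposition 3. These hold together with probability $1-O(1/T)$. We show that for all $t\ge0$,
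$$\operatorname{tv}(t+s)\le F_n(t)+O(1/T),\qquad F_n(t+s)\le\operatorname{tv}(t)+O(1/T).\tag{10}$$

For $t>C_0\log q$, the first inequality follows from the bound $\operatorname{tv}(t)\ll\sqrt n\,\kappa^t$. Otherwise, let $\nu$ be the image under $\pi$ of the restriction of $\mu_t$ to $\{\mu_t\le1/n\}$. Put
$$B=\{y\in Q:\nu(y)>T^{4d+1}/n\},\qquad\nu'=\nu1_{Q\setminus B}.$$
Then $|B|\le nT^{-4d-1}$. By Proposition 3, $\nu'$ has mass at least $1-F_n(t)-O(1/T)$. Also $\nu'\le\pi_*\mu_t$ and $n\|\nu'\|_2^2\le T^{4d+1}$. Cauchy–Schwarz and (9) give
$$\operatorname{tv}(t+s)\le1-\nu'(Q)+O\big(\kappa^sT^{2d+1/2}\big)\le F_n(t)+O(1/T).$$

For the second inequality, let $U=\{\mu_t>T/n\}$. Since $|U|\le n/T$, we have $\mu_t(U)\le\operatorname{tv}(t)+1/T$. The restriction of $\mu_t$ to $\Gamma\setminus U$ has $\ell^2$ norm at most $\sqrt{T/n}$. The set $\{\mu_{t+s}>1/n\}$ has at most $n$ elements. By (F1) and Cauchy–Schwarz,
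$$F_n(t+s)\le\mu_t(U)+O(\rho^s\sqrt T).$$
This proves (10).

Taking $T=\log^2q$ gives (1) with probability $1-O(\log^{-2}q)$. In Model B, letting $q$ run through the powers of $2$ gives a set of primes of density one.

### Cutoff and profile

By (F2), $F_n(t)\to1$ when $t\sim(1-\varepsilon)\log n/h$, and $F_n(t)\to0$ when $t\sim(1+\varepsilon)\log n/h$. Together with (1), this proves Theorem B(1).

Now let $\mu$ be simple random walk on a free group of rank $k$. Then $\mu_t$ is constant on spheres. The spheres of mass less than $t^{-2}$ have total mass $O(1/t)$. Hence, with probability $1-o(1)$,
$$-\log\mu_t(X_t)=|X_t|\log(2k-1)+O(\log t).$$
The word length $|X_t|$ is a biased nearest-neighbour walk, reflected at $0$. It satisfies the central limit theorem with drift $(k-1)/k$ and variance $(2k-1)/k^2$ per step. So $F_n\to\Phi(-z)$ at the time in Theorem A(1), and also after a shift of that time by $O(\log\log n)$. The profile in both models now follows from (1).

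### Distances for free generators

Let $R=\lceil\log_{2k-1}n\rceil$ and $T=\log^2q$. The ball of radius $R-\log\log n$ has $o(n)$ elements, which gives the lower bound.

The sphere $\mathcal S_R\subset\Gamma$ has at least $n$ elements, so $\mu_t\le1/n$ on it for every $t$. The drift is at least $1/2$, so for large $n$ the walk visits $\mathcal S_R$ by time $3R$ with probability at least $1/2$. Thus $\mu_t(\mathcal S_R)\ge1/(6R)$ for some $t\le3R\le C_0\log q$.

Since $1/T=o(1/R)$, Proposition 3 forces $|\pi(\mathcal S_R)|>nT^{-4d-1}$. By (9), the uniform measure on $\pi(\mathcal S_R)$ is within $O(1/T)$ of uniform on $Q$ after $s=O(\log\log n)$ further steps. The ball of radius $R+s$ in $Q$ therefore misses $O(n/T)$ elements. This completes the proofs of Theorem A and Theorem B(2).

### Distances for arbitrary generators

The lower bound in Theorem B(3) follows by counting. For the upper bound, fix $R$ and let $\mu$ be uniform on the word ball of radius $R$. By submultiplicativity, this ball has at least $e^{vR}$ elements. Since $H(\mu_t)\ge-\log\|\mu_t\|_2^2$, (F3) gives
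$$h\ge-2\log\|\lambda(\mu)\|\ge vR-O(\log R).$$
By Theorem B(1), along a set $\mathcal P_R$ of primes of density one, almost all elements have word length at most
$$(1+o(1))\,\frac{3R\log p}{vR-O(\log R)}.$$
A diagonal argument gives a set of primes of density one that is contained in each $\mathcal P_R$ up to finitely many exceptions. Letting $R\to\infty$ proves Theorem B(3). $\square$
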